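\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\cM{\mathcal M}
\def\eop{\hfill$\blacksquare$\par\medskip}

\begin{document}

\title{On the number of occurrences of a block of digits in almost all powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $a,b\ge2$ be multiplicatively independent integers, let $w$ be any block of
base $b$ digits, and let $V_w(a^n)$ be the number of occurrences of $w$ in the
base $b$ expansion of $a^n$. We show that
$$
   V_w(a^n)=n^{1-o(1)}
$$
along a set of $n$ of density one, and that this remains true in every fixed
portion of the significant digits. Thus the conjectured exponent is correct for
almost all $n$. The same bound holds for the digits of $a^n\xi$, where $\xi$ is
any irrational number that is not a Liouville number.
\end{abstract}

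\section{Introduction.}

{\bf 1.1. Digits of powers.}
Throughout, $a,b\ge2$ are multiplicatively independent integers. Let
$y=\sum_{i=0}^r e_ib^i$, $e_r\neq0$, be the base $b$ expansion of a positive
integer. A block of digits $w=w_1\ldots w_\ell$ {\it occurs in $y$ at the
position $i$} if $0\le i\le r-\ell+1$ and $e_{i+\ell-1}\ldots e_i=w$. We denote
by $V_w(y)$ the number of such positions, and by $V_w(y;J)$ the number of those
that lie in an interval $J$. Put
$$
  \lambda=\frac{\log a}{\log b},\qquad
  \rho=\min_{p\mid b}\frac{v_p(a)}{v_p(b)},
$$
where $v_p$ is the $p$-adic valuation. Then $\lambda$ is irrational and
$0\le\rho<\lambda$. The leading digit of $a^n$ has position
$\lfloor\lambda n\rfloor$, and the last nonzero digit has position
$\lfloor\rho n\rfloor$. For the powers of $2$ in base $3$ or $10$ we have
$\rho=0$. ``Almost all $n$'' means all $n$ outside a set of natural density zero.

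It is a folklore conjecture that the digits between these two positions behave
like random digits. In particular $V_w(a^n)$ should have order $n$ for every $w$.
Senge and Straus [SS] showed that the number of nonzero digits of $a^n$ tends to
infinity. In 1980, Stewart [St] obtained a rate.\medskip

{\bf Theorem A.} {\it There is $c>0$ such that $a^n$ has at least
$c\log n/\log\log n$ nonzero digits in base $b$ for all large $n$.}\medskip

Less is known for a prescribed digit or block. Erd\H os [Er] conjectured that the
ternary expansion of $2^n$ contains the digit $2$ for all $n\ge9$. Lagarias
[La, Conjecture E], following Furstenberg [Fu2], conjectured that $V_w(a^n)\ge1$
for every $w$ and all large $n$. Narkiewicz [Na] showed that Erd\H os's conjecture
has $O(N^{\log_32})$ exceptions up to $N$; see [La], [HKR] and [Yu] for further
results. As Lagarias stresses, the arguments of [Na] and [La] see only the
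$O(\log N)$ lowest or highest digits and make no use of the middle of the
expansion. Such arguments can produce only logarithmically many occurrences.
Concerning the middle digits, it is known that runs of equal binary digits of
$3^n$ have length $o(n)$ (see [DS]). Other ways in which this expansion fails to
be simple were found recently by Bugeaud [Bu] and Stephan [Ste].

In \S2 we determine the exponent of $V_w(a^n)$ for almost all $n$.\medskip

{\bf Theorem 1.} {\it Let $w$ be a block of base $b$ digits, let $\delta>0$, and
let $\rho\le\alpha<\beta\le\lambda$. Then, for almost all $n$,}
\begin{equation}\label{main}
   V_w(a^n;[\alpha n,\beta n])\ge n^{1-\delta}.
\end{equation}

The exponent $1$ cannot be increased, since $V_w(a^n)\le\lambda n+1$. For example,
for almost all $n$ the digit $2$ occurs $n^{1-o(1)}$ times in the middle third of
the ternary expansion of $2^n$. By Kummer's theorem, $v_p\binom{2y}{y}$ is the
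number of carries in the base $p$ addition $y+y$, and each digit $p-1$ of $y$
causes a carry. So for every odd prime $p$ we get
$$
    v_p\binom{2^{n+1}}{2^n}=n^{1-o(1)}\qquad\text{for almost all } n .
$$

We do not prove the two conjectures above in full. The factor $n^{o(1)}$ is not
replaced by a constant, and the exceptional set is not shown to be finite. Our
results are also ineffective, because they rest on the Subspace Theorem.
\bigskip

{\bf 1.2. Other initial values.}
The method is uniform in the first term of the geometric progression.\medskip

{\bf Theorem 2.} {\it For every block $w$ and all $\delta,\eta>0$ there is $N_0$
with the following property. For every $N\ge N_0$ and every integer $u\ge1$, we
have $V_w(ua^n)\ge N^{1-\delta}$ for all but at most $\eta N$ integers
$n\in[0,N)$.}\medskip

Furstenberg [Fu1] proved that the numbers $a^nb^m\xi$, $n,m\ge0$, are dense modulo
$1$ for every irrational $\xi$. Bourgain, Lindenstrauss, Michel and Venkatesh
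[BLMV] gave a rate of density when $\xi$ is not a Liouville number. For such $\xi$
we count the visits to an interval with $n$ fixed.\medskip

{\bf Theorem 3.} {\it Let $\xi$ be irrational and not a Liouville number. There is
$C=C(a,b,\xi)$ such that for every nonempty open interval $I\subset[0,1)$ and
every $\delta>0$,
$$
   \#\{0\le m\le Cn:\ \{a^nb^m\xi\}\in I\}\ge n^{1-\delta}
$$
for almost all $n$.}\medskip

This applies, for instance, to the decimal digits of $2^n\sqrt2$ and $2^n\pi$.

The proof has two parts. In \S2.2 we use unit equations to show that the
expansions of $a^{n_1}\xi$ and $a^{n_2}\xi$ cannot both be sparse at the same place
unless $n_1$ and $n_2$ are close. In \S2.3 we apply this at all scales and find
$N^{1-o(1)}$ nonzero balanced digits in most of $N$ consecutive expansions. In
\S2.5 we show that, for a suitable integer $D$, each nonzero balanced digit of
$Da^n\xi$ forces a prescribed block nearby in $a^{n+h}\xi$ for most $h$ in a bounded
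range.

\section{Proof of Theorems.}

{\bf 2.1. Marked points.}
We write $\|y\|$ for the distance from $y$ to $\ZZ$, and $e(y)=\exp(2\pi iy)$. The
constants $A,B,c_0,c_1,c_2$ depend only on $a$ and $b$. Let $A$ be an integer with
$b^A>a$. For a real number $\xi$ and $(n,m)\in\ZZ^2$ put
$$
   g(n,m)=a^nb^m,\qquad
   \gamma(n,m)=\frac{\lfloor g(n,m)\xi+1/2\rfloor}{g(n,m)} .
$$
Then
\begin{equation}\label{near}
   g(n,m)\gamma(n,m)\in\ZZ,\qquad |\xi-\gamma(n,m)|\le\frac1{2g(n,m)},
\end{equation}
and a number that satisfies (\ref{near}) with strict inequality is equal to
$\gamma(n,m)$. We call $(n,m)$ {\it marked} (for $\xi$) if
$\gamma(n,m+1)\neq\gamma(n,m)$. We refer to $n$ as the {\it row}, and set
$\cM_n=\{m:(n,m)\text{ is marked}\}$.\medskip

{\bf Lemma 1.} {\it
{\rm(i)} For $m<m'$, we have $\gamma(n,m)=\gamma(n,m')$ if and only if
$\cM_n\cap[m,m')=\emptyset$. In this case $\|g(n,m)\xi\|\le b^{m-m'}/2$.

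{\rm(ii)} If $m\in\cM_n$, then $\|g(n,m)\xi\|\ge1/(2b)$.

{\rm(iii)} If $m\in\cM_n$ and $h\ge0$, then
$\cM_{n-h}\cap[m,m+Ah]\neq\emptyset$.}\medskip

{\bf Proof.} (i) The ``if'' part is clear. Let $\gamma=\gamma(n,m)=\gamma(n,m')$
and $m\le k<m'$. Then $g(n,k)\gamma\in\ZZ$ and
$g(n,k)|\xi-\gamma|\le b^{k-m'}/2<1/2$. Hence $\gamma(n,k)=\gamma$. The case $k=m$
gives the last assertion.

(ii) If $\|g(n,m)\xi\|<1/(2b)$, then $\gamma(n,m)$ satisfies (\ref{near}) strictly
at $(n,m+1)$, so $(n,m)$ is not marked.

(iii) Let $h\ge1$, and suppose that the intersection is empty. Then
$\gamma=\gamma(n-h,m)$ is equal to $\gamma(n-h,m+Ah+1)$. So $g(n,m)\gamma\in\ZZ$ and
$$
   |\xi-\gamma|\le\frac1{2g(n-h,m+Ah+1)}<\frac1{2g(n,m+1)} .
$$
Hence $\gamma(n,m)=\gamma(n,m+1)=\gamma$, contrary to $m\in\cM_n$. \eop
\medskip

{\bf 2.2. Unit equations and pairs of rows.}
Let $S$ be the set of primes dividing $ab$. For an integer $x\neq0$, let $[x]$ be
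the largest divisor of $|x|$ that has no prime factor in $S$. We need the following
consequence of the $p$-adic Subspace Theorem of Schmidt and Schlickewei.\medskip

{\bf Theorem B.} [Ev, Corollary 1] {\it Let $r\ge2$, $c>0$ and $0\le d<1$. There are
only finitely many $(x_1,\ldots,x_r)\in\ZZ^r$ such that $\gcd(x_1,\ldots,x_r)=1$,
$x_1+\cdots+x_r=0$, no proper nonempty subsum vanishes, and}
$$
    [x_1]\cdots[x_r]\le c\,\big(\max_i|x_i|\big)^d .
$$

Let $H(p/q)=\max(|p|,|q|)$ for coprime $p,q$. The vectors $(v_p(a))_{p\in S}$ and
$(v_p(b))_{p\in S}$ are linearly independent. Hence there is $c_0>0$ such that
\begin{equation}\label{height}
   \log H(a^nb^m)\ge c_0\max(|n|,|m|),\qquad (n,m)\in\ZZ^2 .
\end{equation}

Consider a relation
\begin{equation}\label{rel}
   \sum_{i=1}^{r}\frac{u_i}{g(z_i)}=0,\qquad
   u_i\in\ZZ\setminus\{0\},\quad z_i\in\ZZ^2,\quad r\le K+1,
\end{equation}
in which no proper nonempty subsum vanishes. Let $(x_1,\ldots,x_r)$ be a primitive
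integer vector proportional to its terms. Then $[x_i]\le|u_i|$. Theorem~B with
$d=1/2$ gives $\max|x_i|\le C(K)\prod|u_i|^2$, where $C(K)$ depends only on $K,a,b$.
Since $g(z_j)/g(z_i)=(x_i/x_j)(u_j/u_i)$, we obtain from (\ref{height})
\begin{equation}\label{diam}
   c_0|z_i-z_j|_\infty\le\log C(K)+3\sum_{l=1}^r\log|u_l|,\qquad 1\le i,j\le r .
\end{equation}
Fix an integer $B>A+1+(1+6\log ab)/c_0$, and put
$L^*(K)=\max(1,\lceil\log C(K)\rceil)$.\medskip

{\bf Lemma 2.} {\it There is $c_1\ge1$ with the following property. Let $K\ge2$ and
$L\ge L^*(K)$ be integers, let $\xi\in\RR$, and let $n_1,n_2,m_0$ be integers with
$$
   |n_1-n_2|\le KL,\qquad \cM_{n_1}\cap[m_0,m_0+AKL]\neq\emptyset .
$$
For $i=1,2$, let $t_i$ be the number of cells
\begin{equation}\label{cells}
    [m_0+jL,\,m_0+(j+1)L),\qquad -BK\le j<BK,
\end{equation}
that meet $\cM_{n_i}$. Then}
\begin{equation}\label{unc}
    |n_1-n_2|\le c_1(t_1+t_2)L .
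\end{equation}

{\bf Proof.} We may assume that $n_1\ne n_2$ and $t_1+t_2<K$. Note that $t_1\ge1$.
Put $m_\pm=m_0\pm BKL$ and
$$
   y_{i,j}=\gamma(n_i,m_0+(j+1)L)-\gamma(n_i,m_0+jL),\qquad
   y_\pm=\gamma(n_2,m_\pm)-\gamma(n_1,m_\pm).
$$
Going round the rectangle with corners $(n_i,m_\pm)$, we get
\begin{equation}\label{loop}
   \sum_{j}y_{1,j}-\sum_{j}y_{2,j}+y_+-y_-=0 .
\end{equation}
By (\ref{near}), there are integers $u_{i,j}$ and $u_\pm$ with
$$
   y_{i,j}=\frac{u_{i,j}}{g(n_i,m_0+(j+1)L)},\qquad
   |u_{i,j}|\le\frac{1+b^L}2<b^L,
$$
$$
   y_\pm=\frac{u_\pm}{g(\max(n_1,n_2),m_\pm)},\qquad |u_\pm|\le a^{KL}.
$$
By Lemma 1(i), $y_{i,j}\neq0$ exactly when the $j$-th cell meets $\cM_{n_i}$. Thus
(\ref{loop}) has at most $K+1$ nonzero terms, and one of them is $y_{1,j_0}$ with
$0\le j_0\le AK$. Split the nonzero terms into minimal vanishing subsums. The
subsum $\Sigma$ that contains $y_{1,j_0}$ has the form (\ref{rel}).

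Suppose that $\Sigma$ contains $y_+$ or $y_-$. Then (\ref{diam}) gives
$$
   c_0(B-A-1)KL\le L+3KL\log b+6KL\log a\le(1+6\log ab)KL,
$$
contrary to the choice of $B$.

Suppose that all terms of $\Sigma$ come from the row $n_1$, and let $j$ be the
largest index that occurs. After multiplication by $g(n_1,m_0+jL)$, all the other
terms become integers. The term $y_{1,j}$ becomes $u_{1,j}/b^L$, which is not an
integer. This is again a contradiction.

So $\Sigma$ consists of terms $y_{i,j}$, and both rows occur. Now (\ref{diam}) gives
$$
   c_0|n_1-n_2|\le L+3(t_1+t_2)L\log b\le(1+3\log b)(t_1+t_2)L,
$$
and (\ref{unc}) follows. \eop
\medskip

{\bf 2.3. Induction on scales.}
The threshold $L^*(K)$ is ineffective. What matters below is that $B$ and $c_1$ do
not depend on $K$. Put
$$
   W(n,m,T)=\#\big(\cM_n\cap[m-T,m+T]\big).
$$

{\bf Lemma 3.} {\it For every $\epsilon>0$ there is $C_\epsilon=C_\epsilon(a,b)$ such
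that for every $\xi\in\RR$, every marked point $(n_0,m_0)$ and every integer
$N\ge1$,}
\begin{equation}\label{harm}
   \sum_{0\le h<N}\frac1{W(n_0-h,m_0,4BN)}\le C_\epsilon N^\epsilon .
\end{equation}

{\bf Proof.} All denominators in this proof are positive, by Lemma 1(iii). Let
$K\ge2$ and $L_0\ge L^*(K)$ be integers, let $L_j=K^jL_0$, and let
$$
   G_j=\sup\ \sum_{0\le h<L_j}\frac1{W(n_0-h,m_0,2BL_j)},
$$
where the supremum is over all marked points $(n_0,m_0)$. Clearly $G_0\le L_0$. We
claim that
\begin{equation}\label{rec}
    G_j\le c_2(\log K)\,G_{j-1},\qquad j\ge1 .
\end{equation}

Fix a marked point $(n_0,m_0)$. Put $L=L_{j-1}$ and $n_i=n_0-iL$ for $0\le i<K$. Let
$t_i$ be the number of cells (\ref{cells}) that meet $\cM_{n_i}$. By Lemma 1(iii),
each $\cM_{n_i}$ meets $[m_0,m_0+AKL]$. Hence $t_i\ge1$, and Lemma 2 gives
$|i-i'|\le c_1(t_i+t_{i'})$. If $t_{i'}$ is the smallest of these numbers, then
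$t_i\ge|i-i'|/(2c_1)$ for all $i$. Therefore
\begin{equation}\label{sumt}
    \sum_{0\le i<K}\frac1{t_i}\le1+4c_1(1+\log K).
\end{equation}

Fix $i$. Using the cells from one residue class modulo $4B+2$, we find points
$m_1,\ldots,m_t\in\cM_{n_i}$ in the cells (\ref{cells}), with $t\ge t_i/(4B+2)$, whose
mutual distances exceed $4BL$. The intervals $[m_l-2BL,m_l+2BL]$ are disjoint and lie
in $[m_0-2BKL,m_0+2BKL]$. By the inequality between the arithmetic and harmonic means,
$$
   \sum_{0\le h<L}\frac1{W(n_i-h,m_0,2BKL)}
   \le\frac1{t^2}\sum_{l=1}^t\ \sum_{0\le h<L}\frac1{W(n_i-h,m_l,2BL)}
   \le\frac{(4B+2)G_{j-1}}{t_i}.
$$
Summing over $i$ and using (\ref{sumt}), we obtain (\ref{rec}).

Now choose $K$ with $c_2\log K\le K^\epsilon$, and write $L^*=L^*(K)$. If $N<L^*$, the
sum in (\ref{harm}) is at most $L^*$. Otherwise define $J\ge0$ by
$K^JL^*\le N<K^{J+1}L^*$, and take $L_0=\lceil N/K^J\rceil$. Then $L^*\le L_0\le KL^*$
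and $N\le L_J\le2N$. So the sum in (\ref{harm}) is at most
$G_J\le L_0K^{\epsilon J}\le KL^*N^\epsilon$. \eop
\medskip

{\bf 2.4. A marked point in the middle of the expansion.}
Lemma 3 needs one marked point to start from. The next lemma is a standard application
of Ridout's theorem; compare the bound for runs in [DS]. We deduce it from
Theorem~B.\medskip

{\bf Lemma 4.} {\it Let $\xi=D$ be a positive integer and let
$\rho<\alpha<\beta<\lambda$. Then $\cM_n\cap[-\beta n,-\alpha n]\neq\emptyset$ for all
large $n$.}\medskip

{\bf Proof.} Suppose that this fails for infinitely many $n$. For such $n$, put
$m=\lfloor\beta n\rfloor$ and $m'=\lceil\alpha n\rceil$. By Lemma 1(i),
$\|Da^nb^{-m}\|\le b^{m'-m}/2$. Thus
$$
    Da^n=u_1b^m+u_2,\qquad u_1,u_2\in\ZZ,\quad |u_2|\le b^{m'}/2 .
$$
Let $n$ be large. Since $\beta>\rho$, we have $b^m\nmid Da^n$, so $u_2\neq0$. Since
$\alpha<\lambda$, we have $|u_2|<Da^n$, so $0<u_1b^m\le2Da^n$. Divide
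$(Da^n,-u_1b^m,-u_2)$ by its greatest common divisor $G$. Call the result
$(x_1,x_2,x_3)$, and put $X=\max|x_i|$. Then $Da^n/G\le X\le2Da^n$ and
$$
   1\le[x_1][x_2][x_3]\le D\,u_1|u_2|/G\le DXb^{m'-m}.
$$
This shows that $X\to\infty$. It also shows that $[x_1][x_2][x_3]\le cX^d$, with
$d=1-(\beta-\alpha)/\lambda$ and $c$ independent of $n$. This contradicts Theorem B.
\eop
\medskip

{\bf 2.5. From a marked point to a prescribed interval.}
In this subsection $I\subset[0,1)$ is a fixed nonempty open interval. Lemma 5 is a
second moment argument for dilations, of the kind used by Berend and Peres [BP] and by
Alon and Peres [AP]. In Lemma 7, the passage from a small difference to a dense
difference set comes from [Fu1]. Its use to bound the size of an orbit from below
comes from [BLMV].

Since $\lambda$ is irrational, the discrepancy of the points
\begin{equation}\label{rot}
     \{h\lambda+c\},\qquad 0\le h<R,
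\end{equation}
tends to $0$ as $R\to\infty$, uniformly in $c\in\RR$. We shall use this as follows. If
$\sigma>0$, $h\ge0$ and $a^h\sigma\le1$, then $m_h=\lceil-\log_b(a^h\sigma)\rceil$
satisfies
\begin{equation}\label{mant}
   0\le m_h\le1+\log_b(1/\sigma),\qquad
   a^hb^{m_h}\sigma=b^{t_h},\qquad t_h=\{h\lambda+\log_b\sigma\}.
\end{equation}

{\bf Lemma 5.} {\it For every $\eta>0$ there is an integer $k\ge2$ such that for every
$Q\ge1$ there is an integer $R_1\ge1$ with the following property. Let
$0<\sigma\le a^{-R_1}$, and let $x_1,\ldots,x_k$ be real numbers with
$\sigma\le|x_i-x_j|\le Q\sigma$ for $i\neq j$. Then, for all but at most $\eta R_1$
integers $h\in[0,R_1)$, there is $i$ with $\{a^hb^{m_h}x_i\}\in I$.}\medskip

{\bf Proof.} Let $\varphi$ be a continuous function on $\RR/\ZZ$ with support in $I$
and integral $2$. A suitable Fej\'er mean $f(x)=\sum_{|q|\le q_0}f_qe(qx)$ of
$\varphi-1$ has $f_0=1$ and is negative outside $I$. Put
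$\kappa=\big(\sum_{q\neq0}|f_q|^2\big)^{-1}$, $d_i=(x_i-x_1)/\sigma$ and
$$
    F(t)=\frac1{k^2}\sum_{0<|q|\le q_0}\Big|\sum_{i=1}^ke(qb^td_i)\Big|^2,
    \qquad 0\le t\le1 .
$$
By (\ref{mant}), $a^hb^{m_h}x_i=a^hb^{m_h}x_1+b^{t_h}d_i$. If none of these $k$ points
lies in $I$ modulo $1$, then the sum of the values of $f$ at them is negative. By the
Cauchy--Schwarz inequality this implies $F(t_h)\ge\kappa$.

Integration by parts gives $\int_0^1e(qb^td)\,dt=O(1/|d|)$ for $q,d\neq0$. The numbers
$d_i$ are at mutual distances at least $1$, so
$$
    \int_0^1F(t)\,dt=O\Big(\frac{\log k}k\Big),
$$
with a constant that depends only on $I$ and $b$. Fix $k$ so that the integral is at
most $\kappa\eta/2$. The derivative of $F$ is bounded in terms of $I$, $b$ and $Q$. By
(\ref{rot}), there is $R_1$, independent of $\sigma$ and of the $x_i$, such that
$\sum_{0\le h<R_1}F(t_h)\le\kappa\eta R_1$. Hence $F(t_h)\ge\kappa$ for at most
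$\eta R_1$ values of $h$. \eop

For an integer $Q\ge2$, the {\it intervals of level $i$} are the intervals
$[rQ^{-i},(r+1)Q^{-i})$, $0\le r<Q^i$.\medskip

{\bf Lemma 6.} {\it Let $k\ge2$, $Q=(2k)^4$ and $j\ge1$. Let $X\subset[0,1)$, and suppose
that $X-X$, taken modulo $1$, meets every interval of level $4j$. Then there are
$\sigma\in[Q^{-4j},Q^{-j}]$ and $k$ points of $X$ whose mutual distances lie in
$[\sigma,Q\sigma]$.}\medskip

{\bf Proof.} Let $M$ be the number of intervals of level $4j$ that meet $X$. The
difference set of two such intervals meets at most two intervals of that level. So
$2M^2\ge Q^{4j}$.

Suppose that, for each $i\in(j,4j]$, every interval of level $i-1$ contains fewer than
$2k$ intervals of level $i$ that meet $X$. Then $M\le Q^j(2k)^{3j}\le Q^{2j}/2$, which
is impossible. So, for some such $i$, one interval of level $i-1$ contains $2k$
intervals of level $i$ that meet $X$. We take a point of $X$ from every second one of
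them, and put $\sigma=Q^{-i}$. \eop

{\bf Lemma 7.} {\it For every $\eta>0$ there are positive integers $D,R,T$ with the
following property. Let $x\in\RR$ and $\|Dx\|\ge1/(2b)$. Then, for all but at most
$\eta R$ integers $h\in[0,R)$, there is an integer $m$ with}
\begin{equation}\label{hit}
     |m|\le T,\qquad \{a^hb^mx\}\in I .
\end{equation}

{\bf Proof.} We first choose the constants. Take $k$ from Lemma 5 with $\eta/4$ in place
of $\eta$. Put $Q=(2k)^4$, take the corresponding $R_1$, and fix $j$ with
$Q^j\ge a^{R_1}$.

By Borel's theorem on normal numbers, the sequence $(b^{t+m})_{m\ge0}$ is dense modulo
$1$ for almost all $t\in[0,1)$. Let $\Omega$ be the set of $t\in[0,1)$ for which the
points $\{b^{t+m}\}$, $0\le m\le T_1$, meet every interval of level $4j$. We choose $T_1$
so that $\Omega$ has measure greater than $1-\eta/8$. The set $\Omega$ is a finite union
of intervals. So there is $R\ge4R_1/\eta$ such that, for every $c$, at most $\eta R/4$
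of the points (\ref{rot}) lie outside $\Omega$. Put
$$
   P=a^R,\qquad D=\prod_{i=1}^P(b^i-1),\qquad \sigma_0=\frac1{2Db^{P+1}},
$$
$$
   T_2=P+T_1+1+\lceil\log_b(1/\sigma_0)\rceil,\qquad
   T=T_2+1+\lceil4j\log_bQ\rceil .
$$

Now let $\|Dx\|\ge1/(2b)$. By the pigeonhole principle there are $0\le i<i'\le P$ such
that $y=(b^{-i}-b^{-i'})x$ satisfies $\|y\|\le1/P$. We have
$$
     Dx=\frac{Db^{i'}}{b^{i'-i}-1}\,y,
$$
and the coefficient is a positive integer not exceeding $Db^P$. Hence
$\sigma_0\le\|y\|\le a^{-R}$.

Apply (\ref{mant}) with $\sigma=\|y\|$. For all but at most $\eta R/4$ integers
$h\in[0,R)$ we have $t_h\in\Omega$. Fix such an $h$, and let $X_h$ be the set of the
fractional parts $\{a^hb^mx\}$ with $|m|\le T_2$. For $0\le m\le T_1$ we have
$$
    b^{t_h+m}\equiv\pm\big(a^hb^{m_h+m-i}x-a^hb^{m_h+m-i'}x\big)\pmod1 .
$$
Thus $X_h-X_h$, taken modulo $1$, meets every interval of level $4j$. Lemma 6 provides
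$k$ points of $X_h$ to which Lemma 5 applies. Hence, for all but at most $\eta R_1/4$
integers $h'\in[0,R_1)$, there are $x'\in X_h$ and $0\le m'\le1+4j\log_bQ$ with
$\{a^{h'}b^{m'}x'\}\in I$. As $a^{h'}b^{m'}$ is an integer, (\ref{hit}) is then solvable
with $h+h'$ in place of $h$.

Call an exponent {\it bad} if (\ref{hit}) has no solution for it. We have shown that
$h+h'$ is bad for at most $\eta RR_1/2$ pairs $(h,h')\in[0,R)\times[0,R_1)$. Every
integer in $[R_1,R)$ is the sum of exactly $R_1$ such pairs. So $[0,R)$ contains at most
$\eta R/2+R_1\le\eta R$ bad exponents. \eop
\medskip

{\bf 2.6. The number of visits in a row.}
We now combine Lemma 3, applied to $D\xi$, with Lemma 7.\medskip

{\bf Lemma 8.} {\it Let $I\subset[0,1)$ be a nonempty open interval, and let
$\delta,\eta>0$. There are positive integers $D$ and $N_0$ with the following property.
Let $N\ge N_0$, let $\xi\in\RR$, and let $(n_0,m_0)$ be marked for $D\xi$. Then, for all
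but at most $\eta N$ integers $n\in(n_0-N,n_0]$,}
\begin{equation}\label{visits}
    \#\{m:\ |m-m_0|\le5BN,\ \{a^nb^m\xi\}\in I\}\ge N^{1-\delta}.
\end{equation}

{\bf Proof.} Take $D,R,T$ from Lemma 7 with $\eta/4$ in place of $\eta$. The sets
$\cM_n$ now refer to $D\xi$. Call a row $n\in(n_0-N,n_0]$ {\it sparse} if
$W(n,m_0,4BN)<N^{1-\delta/2}$. By Lemma 3 with $\epsilon=\delta/4$, there are at most
$C_{\delta/4}N^{1-\delta/4}$ sparse rows.

Divide the $N$ rows into groups $[n_1,n_1+R)$, leaving fewer than $R$ rows over. Discard
the leftover rows and all groups whose first row $n_1$ is sparse. In this way we lose at
most $R+RC_{\delta/4}N^{1-\delta/4}\le\eta N/2$ rows, if $N_0$ is large.

Consider a remaining group, and put $\cM'=\cM_{n_1}\cap[m_0-4BN,m_0+4BN]$. For
$m_1\in\cM'$, the number $x=a^{n_1}b^{m_1}\xi$ satisfies $\|Dx\|\ge1/(2b)$ by Lemma
1(ii). Say that $(m_1,h)$ {\it succeeds} if $\{a^{n_1+h}b^m\xi\}\in I$ for some $m$ with
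$|m-m_1|\le T$. By Lemma 7, each $m_1\in\cM'$ fails for at most $\eta R/4$ integers
$h\in[0,R)$. Hence, for all but at most $\eta R/2$ of these $h$, at least half of the
points of $\cM'$ succeed. One value of $m$ serves at most $2T+1$ points $m_1$. So, for
$n=n_1+h$ and large $N_0$, the left side of (\ref{visits}) is at least
$$
     \frac{\#\cM'}{4T+2}\ge\frac{N^{1-\delta/2}}{4T+2}\ge N^{1-\delta}.
$$
The remaining groups contain at most $\eta N/2$ exceptional rows in all. None of the
conditions on $N_0$ involves $\xi$, $n_0$ or $m_0$. \eop
\medskip

{\bf 2.7. End of proof.}
Let $w$ be a block of length $\ell$. Let $I_w$ be the interior of the set of numbers in
$[0,1)$ whose base $b$ expansion begins with $1w1$. If $y$ is a positive integer and
$\{b^my\}\in I_w$, then $w$ occurs in $y$ at the position $-m-\ell-1$. The two digits $1$
ensure that this occurrence lies inside the expansion of $y$.

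We also use a simple remark. Let $0<\kappa<1$, and suppose that a set $E$ of positive
integers has at most $\eta\lfloor\kappa n_0\rfloor$ elements in
$(n_0-\lfloor\kappa n_0\rfloor,n_0]$ for all large $n_0$. Then $E$ has upper density at
most $\eta$. Indeed, $[1,X]$ is a disjoint union of such intervals and of an initial
segment of bounded length.\medskip

{\it Proof of Theorem 1.}
Put $\alpha'=(2\alpha+\beta)/3$ and $\beta'=(\alpha+2\beta)/3$. Fix $\kappa\in(0,1)$ with
\begin{equation}\label{kappa}
    \alpha'-5B\kappa>\alpha,\qquad \beta'+5B\kappa<\beta(1-\kappa).
\end{equation}
Let $\eta>0$, and take $D$ from Lemma 8 for $I_w$, $\delta/2$ and $\eta$. Let $n_0$ be
large and $N=\lfloor\kappa n_0\rfloor$. By Lemma 4, there is a point $(n_0,m_0)$, marked
for $D$, with $\alpha'n_0\le-m_0\le\beta'n_0$. We apply Lemma 8 with $\xi=1$.

By (\ref{kappa}), if $n\in(n_0-N,n_0]$ and $|m-m_0|\le5BN$, then the position
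$-m-\ell-1$ lies in $[\alpha n,\beta n]$. Also $N^{1-\delta/2}\ge n^{1-\delta}$ for large
$n_0$. So (\ref{main}) fails for at most $\eta N$ integers $n\in(n_0-N,n_0]$. By the
remark, the exceptional set has upper density at most $\eta$. Since $\eta$ is arbitrary,
it has density zero. \eop

{\it Proof of Theorem 2.}
Take $D$ and $N_0$ from Lemma 8 for $I_w$, $\delta$ and $\eta$. Put $n_0=N-1$. For the
number $Du$ we have $\gamma(n_0,0)=Du$, while $\gamma(n_0,m)=0$ for all sufficiently
negative $m$. So the row $n_0$ contains a marked point. Lemma 8 with $\xi=u$ gives the
assertion. \eop

{\it Proof of Theorem 3.}
By assumption there is $\mu>0$ such that $\|q\xi\|\ge q^{-\mu}$ for all large integers
$q$. Let $\eta>0$, and take $D$ from Lemma 8 for $I$, $\delta/2$ and $\eta$. Let $n_0$ be
large, so that in particular $D\le b^{n_0}$. Put $N=\lfloor n_0/2\rfloor$, $m_1=5Bn_0$
and $C'=\lceil\mu(1+A+5B)\rceil$. Then
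$$
     \|Da^{n_0}b^{m_1}\xi\|\ge b^{-C'n_0}.
$$
By Lemma 1(i), there is $m_0\in[m_1,m_1+C'n_0)$ such that $(n_0,m_0)$ is marked for
$D\xi$. If $n\in(n_0-N,n_0]$ and $|m-m_0|\le5BN$, then $0\le m\le Cn$, where
$C=2(C'+10B)$. This constant does not depend on $I$, $\delta$ or $\eta$. By Lemma 8 and
the remark, the inequality of Theorem 3 fails on a set of upper density at most $\eta$.
Since $\eta$ is arbitrary, the theorem follows. \eop
\bigskip

{\bf Bibliography.}\medskip

[AP] Alon, N., Peres, Y., Uniform dilations, Geom. Funct. Anal. 2 (1992), 1--28.

[BP] Berend, D., Peres, Y., Asymptotically dense dilations of sets on the circle,
J. London Math. Soc. (2) 47 (1993), 1--17.

[BLMV] Bourgain, J., Lindenstrauss, E., Michel, P., Venkatesh, A., Some effective results
for $\times a\times b$, Ergodic Theory Dynam. Systems 29 (2009), 1705--1722.

[Bu] Bugeaud, Y., On the binary representation of powers of $3$, arXiv:2608.23017.

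[DS] Drmota, M., Spiegelhofer, L., The joint distribution of binary and ternary digits
sums, arXiv:2501.00850.

[Er] Erd\H os, P., Some unconventional problems in number theory, Math. Mag. 52 (1979),
67--70.

[Ev] Evertse, J.-H., On sums of $S$-units and linear recurrences, Compositio Math. 53
(1984), 225--244.

[Fu1] Furstenberg, H., Disjointness in ergodic theory, minimal sets, and a problem in
Diophantine approximation, Math. Systems Theory 1 (1967), 1--49.

[Fu2] Furstenberg, H., Intersections of Cantor sets and transversality of semigroups,
Problems in Analysis, Princeton Univ. Press, Princeton, 1970, 41--59.

[HKR] Holdum, S.T., Klausen, F.R., Rasmussen, P.M.R., Powers in prime bases and a problem
on central binomial coefficients, arXiv:2601.09510.

[La] Lagarias, J.C., Ternary expansions of powers of $2$, J. London Math. Soc. (2) 79
(2009), 562--588.

[Na] Narkiewicz, W., A note on a paper of H. Gupta concerning powers of two and three,
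Univ. Beograd. Publ. Elektrotehn. Fak. Ser. Mat. Fiz. 678--715 (1980), 173--174.

[SS] Senge, H.G., Straus, E.G., PV-numbers and sets of multiplicity, Period. Math.
Hungar. 3 (1973), 93--100.

[Ste] Stephan, R., Aperiodicity and subword complexity in the binary expansion of powers
of three, arXiv:2607.14774.

[St] Stewart, C.L., On the representation of an integer in two different bases,
J. Reine Angew. Math. 319 (1980), 63--72.

[Yu] Yu, H., Ternary expansions of $2^n$, arXiv:2611.35742.

\end{document}
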